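\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cc{{\curvearrowright}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Principal algebraic actions as direct factors of Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every expansive principal algebraic action of every countably infinite group is a direct factor of a Bernoulli shift, and so is Bernoulli if the group is amenable and acts faithfully. Expansiveness can be replaced by a spectral condition with a sharp exponent. At the critical exponent we find a principal action of the trefoil group that has completely positive entropy and is not Bernoulli.
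\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countably infinite group and let $f$ be an $n\times n$ matrix over $\Z\Gamma$. The Pontryagin dual $X_f$ of the left module $(\Z\Gamma)^n/(\Z\Gamma)^nf$ is a compact abelian group on which $\Gamma$ acts by automorphisms. We give it Haar measure and call $\Gamma\cc X_f$ a {\em principal algebraic action}. It is expansive exactly when $f$ is invertible over $l^1(\Gamma)$.

The entropy of these actions is now understood. After [De06] and [DS07] treated certain amenable groups, [Bo11] showed that an expansive principal action of a residually finite group has entropy $\log\det(f)$, where $\det$ is the Fuglede--Kadison determinant. The formula holds for every $f$ that is injective on $l^2(\Gamma)^n$, by [LT14] for amenable groups and [Ha16] for sofic groups. This paper takes up the next question: how are these actions related to Bernoulli shifts?

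We recall what is known. Ergodic automorphisms of compact abelian groups are Bernoulli [Ka71, Li77, MT78], and so are algebraic $\Z^d$-actions of completely positive entropy [RS95]. For noncommutative groups, [Bo11, \S 5] showed that an expansive principal action is a weak* {\em limit} of factors of Bernoulli shifts, and [Ha19] extended this to $f$ with a square-summable inverse. Results without the limit have depended on special features of $f$ and $\Gamma$. In [Ha21a], $X_f$ is shown to be a factor of a Bernoulli shift when $f$ has a dominant coefficient at a position that is extremal for an invariant order, with growth of degree at least $5$ required in the balanced case. In [LS22], $X_f$ is shown to be Bernoulli for $f=M-a-b$, where $M\ge3$ and a homomorphism $\Gamma\to\Z$ sends $a$ and $b$ to $1$.

We assume nothing about the group and nothing about the shape of $f$. Our hypothesis concerns the spectral distribution function $F=F_f$, where $F(\lambda)$ is the von Neumann dimension of the spectral subspace of $|f|=(f^*f)^{1/2}$ for the interval $[0,\lambda]$. It is
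\begin{equation}\label{eq:S}
\int_0^1 \frac{F(\lambda)^2}{\lambda^3}\,d\lambda<\infty.
\end{equation}
If the action is expansive then $F$ vanishes near $0$ and (\ref{eq:S}) holds. It also holds if $F(\lambda)=O(\lambda^{\alpha})$ for some $\alpha>1$, if $|f|^{-1}$ has finite trace, and for every harmonic model over a transient group (lemma \ref{lem:examples}). Below, $\cong$ denotes measure-conjugacy and $[0,1]^\Gamma$ is the Bernoulli shift whose base is Lebesgue measure. Our main result is:

\begin{thm}\label{thm:main}
Let $\Gamma$ be any countably infinite group and let $f\in M_n(\Z\Gamma)$ satisfy \eqref{eq:S}. Then
$$X_f\times[0,1]^\Gamma\cong[0,1]^\Gamma.$$
If $\Gamma$ is amenable and acts faithfully on $X_f$, then $X_f$ is isomorphic to the Bernoulli shift of entropy $\log\det(f)$.
\end{thm}

Faithfulness is automatic when $X_f\ne0$ and $\Gamma$ has no nontrivial finite normal subgroup. For non-amenable $\Gamma$ we do not prove that the factor $[0,1]^\Gamma$ can be cancelled, so we do not show that $X_f$ itself is Bernoulli. We do show that it is weakly isomorphic to a Bernoulli shift when $\Gamma$ is sofic and acts faithfully, and that it inherits Popa's cocycle superrigidity (\S\ref{sec:splitting}).

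The exponent $1$ cannot be included: for $\Gamma=\Z$ and $f=1-t$ the action is not even ergodic. The results for $\Z^d$ suggest that such zero-entropy factors might be the only obstruction. They are not.

\begin{thm}\label{thm:example}
Let $\Gamma=\langle a,b\mid a^2=b^3\rangle$ and $f=2+a+b+b^2\in\Z\Gamma$. Then $F_f(\lambda)=O(\lambda)$. The action $\Gamma\cc X_f$ is essentially free, is a factor of a Bernoulli shift, has completely positive sofic entropy, and has sofic entropy $\log 2$. But there is no action $Y$ such that $X_f\times Y$ is Bernoulli. In particular, $X_f$ is not Bernoulli.
\end{thm}

Theorem \ref{thm:main} comes from a more general statement, which says that extensions by $X_f$ split measurably. For a single ergodic automorphism, splitting theorems of this kind go back to [Li77].

\begin{thm}\label{thm:split}
Let $f$ satisfy \eqref{eq:S}. Let $\Gamma$ act by automorphisms on a compact metrizable abelian group $X$ that contains $X_f$ as a closed invariant subgroup. If $\Gamma\cc X/X_f$ is essentially free, then $X\cong X_f\times X/X_f$.
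\end{thm}

Finally, we extend the weak containment theorem of [Bo11] and [Ha19] to all injective $f$. For sofic groups these are exactly the principal actions of finite topological entropy [Ha16].

\begin{thm}\label{thm:weak}
If $f\in M_n(\Z\Gamma)$ is injective on $l^2(\Gamma)^n$, then $\Gamma\cc X_f$ is weakly contained in a Bernoulli shift. Hence it is strongly ergodic if $\Gamma$ is non-amenable.
\end{thm}

The earlier papers code $X_f$ by integer configurations and then try to identify the image measure. We instead solve the equation $x\cdot f^*=y$ equivariantly for a given circle-valued process $y$. This amounts to choosing a real lift of $y$ with very little mass near the bottom of the spectrum of $|f|$. We find the lift by an equivariant version of the partial colouring walks of discrepancy theory [Ba10, LM15].

\subsection{Organization}
In \S\ref{sec:prelim} we fix notation and discuss condition (\ref{eq:S}). The lifting problem is solved in \S\ref{sec:rounding}. Theorems \ref{thm:split} and \ref{thm:main} and their corollaries are deduced in \S\ref{sec:splitting}. Theorem \ref{thm:weak} is proved in \S\ref{sec:weak} and theorem \ref{thm:example} in \S\ref{sec:example}.

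\section{Preliminaries: the spectral condition}\label{sec:prelim}

Let $\T=\R/\Z$ and $V=\Gamma\times\{1,\dots,n\}$. The group $\Gamma$ acts on $\R^V$ and $\T^V$ by $(\gamma x)(g,i)=x(\gamma^{-1}g,i)$. Regarding $x$ as a row vector of functions on $\Gamma$, put
$$Rx:=x\cdot f^*.$$
So $R$ is a $\Gamma$-invariant $V\times V$ integer matrix with finitely many nonzero entries in each row and column. It acts on $\R^V$, on $\T^V$ and on $l^2(V)$. Its transpose is $R^*w=w\cdot f$. The dual group of $\T^V$ is $(\Z\Gamma)^n$, and
$$X_f=\{x\in\T^V:\ Rx=0\}.$$

For a bounded $\Gamma$-invariant operator $B$ on $l^2(V)$ let $\Tr B=\sum_{i}\langle B\delta_{e,i},\delta_{e,i}\rangle$. By polar decomposition, the spectral projections of $|R|$ and $|R^*|$ for $[0,\lambda]$ have the same trace, which is $F(\lambda)$. Thus $R$ is injective on $l^2(V)$ iff $R^*$ is, iff $F(0)=0$. In that case $\log\det(f)=\int\log\lambda\,dF(\lambda)$. Condition (\ref{eq:S}) forces $F(0)=0$.

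Assume $F(0)=0$. For $s>0$ let $\lambda(s)=\sup\{\lambda\in[0,1]:F(\lambda)\le s\}$. This number is positive. Let $q_s$ be the spectral projection of $|R^*|$ for $[\lambda(s),\infty)$, and define
$$A_s:=R^*(RR^*)^{-1}q_s,\qquad w(s):=\int_{[\lambda(s),\infty)}\lambda^{-2}\,dF(\lambda).$$
The operator $A_s$ is bounded, invariant and has real entries. It inverts $R$ away from a subspace of dimension at most $s$:
\begin{equation}\label{eq:A}
RA_s=q_s,\qquad \Tr(1-q_s)\le s,\qquad \Tr(A_s^*A_s)=w(s).
\end{equation}
The function $w$ is non-increasing. Put $K(s):=\int_0^sw(t)\,dt$.

\begin{lem}\label{lem:K}
If $f$ satisfies \eqref{eq:S} then $K(n)<\infty$. Hence $K(s)\to0$ as $s\to0$.
\end{lem}

\begin{proof}
If $\lambda(s)\le\lambda<1$ then $F(\lambda)\ge s$, because $F$ is right-continuous. So
$$w(s)\le n+\int_{(0,1)}1_{\{F(\lambda)\ge s\}}\,\lambda^{-2}\,dF(\lambda).$$
Integrate in $s$ and use $\lambda^{-2}=1+2\int_\lambda^1t^{-3}dt$ to obtain
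$$K(n)\le n^2+\int_{(0,1)}F(\lambda)\lambda^{-2}\,dF(\lambda)\le 2n^2+2\int_0^1F(t)^2t^{-3}\,dt.\qedhere$$
\end{proof}

\begin{lem}\label{lem:examples}
Condition \eqref{eq:S} holds in each of the following cases.
\begin{enumerate}
\item $\int_{[0,\infty)}\lambda^{-1}dF(\lambda)<\infty$. This includes every $f$ that is invertible over $l^1(\Gamma)$ or over the group von Neumann algebra, or that has a square-summable inverse.
\item $n=1$, $f(e)\ge\sum_{\gamma\ne e}|f(\gamma)|$, and the group generated by the support of $f$ is not virtually $\Z^d$ for any $d\le2$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case let $C$ be the integral. Then $F(\lambda)\le C\lambda$ and $\int_0^\infty F(\lambda)\lambda^{-2}d\lambda=C$, so the integral in (\ref{eq:S}) is at most $C^2$.

In the second case write $h:=(f+f^*)/2=f(e)(1-x)$. The coefficients of $x$ are bounded in absolute value by those of a finitely supported symmetric probability measure $p$, whose support generates the same group as that of $f$. So $h\ge0$ and
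$$\int_{[0,\infty)}\lambda^{-1}dF_h(\lambda)=\frac1{f(e)}\lim_{r\uparrow1}\sum_{k\ge0}r^k\Tr(x^k)\le\frac1{f(e)}\sum_{k\ge0}p^{*k}(e).$$
The last sum is finite by Varopoulos' classification of recurrent groups [Wo00, theorem 3.24]. If $\|R\xi\|\le\lambda\|\xi\|$ then $\langle\xi\cdot h,\xi\rangle\le\lambda\|\xi\|^2$. Therefore the spectral subspace of $|R|$ for $[0,\lambda]$ meets that of $h$ for $(\lambda,\infty)$ trivially. This gives $F_f\le F_h$, and the first case applies.
\end{proof}

\subsection{Preliminaries: processes and random operators}

All actions below preserve a probability measure on a standard Borel space.

\begin{defn}
A {\em process} on $\Gamma\cc(Y,\nu)$ is a measurable equivariant map $u:Y\to\R^V$. It is determined by the functions $u(e,1),\dots,u(e,n)$ on $Y$, and these may be prescribed arbitrarily. We set
$$\|u\|^2:=\sum_{i=1}^n\int u(e,i)^2\,d\nu,\qquad \Phi(u):=\sum_{i=1}^n\int\phi\big(u(e,i)\big)\,d\nu,$$
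where $\phi$ is the $1$-periodic function with $\phi(t)=t(1-t)$ on $[0,1]$.
\end{defn}

The function $\phi$ is $1$-Lipschitz, vanishes exactly on $\Z$, and satisfies $\phi(t)\le\min(1/4,\dist(t,\Z))$. So $\Phi(u)=0$ iff $u$ is integer-valued almost surely, and $|\Phi(u)-\Phi(u')|\le\sqrt n\,\|u-u'\|$. Processes of finite norm form a Hilbert space, on which $R$ is bounded.

A {\em random operator} on $Y$ is a uniformly bounded measurable equivariant family $B=(B_y)_{y\in Y}$ of operators on $l^2(V)$. These form the finite von Neumann algebra $M_n(L^\infty(Y)\rtimes\Gamma)$, with trace
$$\Tr B=\sum_{i=1}^n\int\langle B_y\delta_{e,i},\delta_{e,i}\rangle\,d\nu(y).$$
If $p$ and $q$ are projections in it, and $p\wedge q$ is the projection onto the intersection of their ranges, then
\begin{equation}\label{eq:meet}
\Tr(p\wedge q)\ge\Tr p-\Tr(1-q).
\end{equation}

Let $G=(G(j))_{j\in V}$ be independent standard Gaussians, independent of $y$. For a random operator $B$ with real entries, the series $(BG)(j)=\sum_kB_y(j,k)G(k)$ converge unconditionally in $L^2$. They define a process $BG$ on the product of $Y$ with the Bernoulli shift that carries $G$. Given $y$, it is a centered Gaussian field with covariance $B_yB_y^*$. In particular $\|BG\|^2=\Tr(BB^*)$. Since the rows of $R$ are finitely supported, $R(BG)=(RB)G$.

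\section{Equivariant rounding}\label{sec:rounding}

This section proves the following theorem, on which theorems \ref{thm:main} and \ref{thm:split} rest.

\begin{thm}\label{thm:rounding}
Let $f$ satisfy \eqref{eq:S} and let $\Gamma\cc(Y,\nu)$ be essentially free. For every process $v$ on $Y$ there is a process $u$ on $Y$ with $\|u\|<\infty$ such that $v-Ru$ is integer-valued almost surely.
\end{thm}

\begin{remark}
In the expansive case this is immediate and freeness is not needed. Replace $v$ by its fractional part and take $u=v\cdot(f^*)^{-1}$. In general this expression has no meaning, and the integer part has to be chosen with care.
\end{remark}

The idea is to move the coordinates of $v$ by small Gaussian steps until they reach $\Z$. Suppose a proportion $\rho$ of them is still away from $\Z$. Then the available steps form a space of dimension $\rho$, so we can afford to make the step orthogonal to a spectral subspace of dimension $\rho/2$. We choose the subspace on which $R^{-1}$ is largest. Lemma \ref{lem:K} will show that the total movement of $u$ is finite. Freeness is used afterwards, to dispense with the Gaussians.

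\begin{lem}\label{lem:step}
Let $v$ be a process on any action $\Gamma\cc(Y,\nu)$, with $s:=\Phi(v)>0$. On the product of $Y$ with a Bernoulli shift there is a process $d$, with conditional mean zero given $Y$, such that $s':=\Phi(v-Rd)$ satisfies
$$s-s'\ge\frac{s^4}{288n^3},\qquad \|d\|^2\le4w(s)(s-s').$$
\end{lem}

\begin{proof}
Let $\delta=s/(2n)$ and $\epsilon^2=\delta^3/18$. Note that $\delta<1$. Let
$$S=\{j\in V:\ \dist(v(j),\Z)\ge\delta\}.$$
This is an equivariant random subset of $V$. Let $p$ be the projection onto $l^2(S)$ and let $\rho=\Tr p$. Splitting the integrals that define $\Phi(v)$ according to whether $(e,i)\in S$, we get $s\le n\delta+\rho/4$. Hence $\rho\ge2s$. Let $\Pi=p\wedge q_s$. By (\ref{eq:A}) and (\ref{eq:meet}),
\begin{equation}\label{eq:Pi}
\Tr\Pi\ge\rho-s\ge\rho/2\ge s.
\end{equation}
Define $d:=\epsilon A_s\Pi G$. It has conditional mean zero. Since $\Pi\le q_s$, we have $Rd=\epsilon\Pi G$.

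\medskip
\noindent{\bf Claim 1}. $s-s'\ge\frac12\epsilon^2\Tr\Pi$.

\begin{proof}
If $\dist(t,\Z)\ge\delta$, then for all $r\in\R$,
\begin{equation}\label{eq:taylor}
\phi(t+r)\le\phi(t)+\phi'(t)r-r^2+3\delta^{-3}r^4.
\end{equation}
Indeed, for $|r|\le\delta$ the first three terms on the right add up to $\phi(t+r)$. For $|r|>\delta$ we have
$$\phi(t+r)-\phi(t)-\phi'(t)r+r^2\le2|r|+r^2\le3\delta^{-3}r^4.$$

Fix $y\in Y$ and $j\in V$. The variable $r=-\epsilon(\Pi G)(j)$ is a centered Gaussian of variance $\epsilon^2\sigma^2$, where $\sigma^2=\Pi_y(j,j)\le1$. If $j\in S$, take expectations in (\ref{eq:taylor}) with $t=v(j)$. The conditional expectation of $\phi(v(j)+r)-\phi(v(j))$ is at most
$$-\epsilon^2\sigma^2+9\delta^{-3}\epsilon^4\sigma^4\le-\tfrac12\epsilon^2\sigma^2.$$
If $j\notin S$ then $\sigma=0$, because $\Pi\le p$, and the same bound holds trivially. Sum over $j=(e,1),\dots,(e,n)$ and integrate over $y$.
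\end{proof}

\noindent{\bf Claim 2}. $\|d\|^2\le\epsilon^2\rho\,w(s)$.

\begin{proof}
Using $\Pi\le p$ and the trace property,
$$\|d\|^2=\epsilon^2\Tr(A_s\Pi A_s^*)\le\epsilon^2\Tr(A_spA_s^*)=\epsilon^2\Tr(pA_s^*A_sp).$$
The operator $A_s$ does not depend on $y$, and $p$ is diagonal. So
$$\Tr(pA_s^*A_sp)=\sum_{i=1}^n\nu\big((e,i)\in S\big)\,\|A_s\delta_{e,i}\|^2\le\rho\Tr(A_s^*A_s)=\rho\,w(s).\qedhere$$
\end{proof}

By claim 1 and (\ref{eq:Pi}), $s-s'\ge\epsilon^2\rho/4\ge\epsilon^2s/2=s^4/(288n^3)$. The first of these inequalities, together with claim 2, gives the bound on $\|d\|^2$.
\end{proof}

\begin{lem}\label{lem:walk}
Let $v$ be a process on $Y$ and let $\eta>0$. There are a Bernoulli shift $\Omega$ and a process $u$ on $Y\times\Omega$ such that
$$\|u\|^2\le4K(\Phi(v)),\qquad\Phi(v-Ru)<\eta.$$
\end{lem}

\begin{proof}
Let $v_0=v$. Apply lemma \ref{lem:step} repeatedly, each time on the product space built so far. This gives processes $d_k$ and $v_k=v_{k-1}-Rd_k$, where we take $d_k=0$ if $\Phi(v_{k-1})=0$. The numbers $s_k=\Phi(v_k)$ satisfy $0\le s_k\le s_{k-1}-s_{k-1}^4/(288n^3)$, so they decrease to $0$.

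The $d_k$ are martingale differences and so are orthogonal. Since $w$ is non-increasing,
$$\|d_1+\dots+d_m\|^2=\sum_{k=1}^m\|d_k\|^2\le4\sum_{k=1}^m\int_{s_k}^{s_{k-1}}w(t)\,dt\le4K(s_0).$$
Take $u=d_1+\dots+d_m$ with $m$ large. A finite product of Bernoulli shifts is a Bernoulli shift.
\end{proof}

Next we simulate $\Omega$ inside $Y$, using the random labelling of a fine partition from [AW13].

\begin{lem}\label{lem:derandom}
Suppose $\Gamma\cc(Y,\nu)$ is essentially free. For every process $v$ on $Y$ and every $\eta>0$ there is a process $u'$ on $Y$ such that
$$\|u'\|^2\le8K(\Phi(v))+\eta,\qquad\Phi(v-Ru')\le\eta.$$
\end{lem}

\begin{proof}
By lemma \ref{lem:walk} there are a Bernoulli shift $\Omega=\Omega_0^\Gamma$ and a process $u$ on $Y\times\Omega$ with
\begin{equation}\label{eq:strict}
\|u\|^2<4K(\Phi(v))+\eta/2,\qquad\Phi(v-Ru)<\eta/2.
\end{equation}
These inequalities survive a small perturbation in norm. So we may assume that each $u(e,i)$ is a bounded Borel function of $y$ and finitely many coordinates of $\omega\in\Omega$. We define the other coordinates of $u$ everywhere by equivariance. There is then a finite $W\subset\Gamma$ such that both left-hand sides in (\ref{eq:strict}) are integrals of bounded functions of $(y,\omega|_W)$.

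Let $\eta'>0$. By freeness, there is a measurable map $\alpha$ from $Y$ to a finite set $J$ such that, for $y$ outside a set of measure $\eta'$, the values $\alpha(\gamma^{-1}y)$ for $\gamma\in W$ are distinct. Choose independent random labels $\omega_j\in\Omega_0$ for $j\in J$, distributed according to the base measure. Define
$$\theta(y)(\gamma):=\omega_{\alpha(\gamma^{-1}y)},\qquad u'(y):=u(y,\theta(y)).$$
For every choice of labels, $\theta:Y\to\Omega$ is equivariant, so $u'$ is a process on $Y$.

For $y$ outside the exceptional set, $\theta(y)|_W$ has the same law as $\omega|_W$. Hence, if $\eta'$ is small enough, the averages of $\|u'\|^2$ and $\Phi(v-Ru')$ over the labels satisfy the strict bounds in (\ref{eq:strict}). By Markov's inequality, each of the two conclusions of the lemma fails with probability less than $1/2$. So some choice of labels satisfies both.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:rounding}]
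By lemma \ref{lem:K}, choose $\eta_k\searrow0$ with $8K(\eta_k)+\eta_k\le4^{-k}$. Let $v_0=v$. Apply lemma \ref{lem:derandom} to $v_{k-1}$ and $\eta_k$ to get a process $u_k$, and put $v_k=v_{k-1}-Ru_k$. Then $\|u_1\|<\infty$, $\Phi(v_k)\le\eta_k$, and
$$\|u_{k+1}\|^2\le8K(\eta_k)+\eta_{k+1}\le4^{-k}.$$
So $u=\sum_ku_k$ converges in norm, and $\Phi(v-Ru)=\lim_k\Phi(v_k)=0$.
\end{proof}

\section{Splitting and its consequences}\label{sec:splitting}

\begin{proof}[Proof of theorem \ref{thm:split}]
The inclusion $X_f\subset X$ is dual to a surjection of modules $\widehat X\to(\Z\Gamma)^n/(\Z\Gamma)^nf$. Since $(\Z\Gamma)^n$ is free, its quotient map lifts to $\widehat X$. Dually, there is a continuous equivariant homomorphism $\iota:X\to\T^V$ which is the identity on $X_f$.

Let $\pi:X\to Y:=X/X_f$ be the quotient map. Since $R\iota$ vanishes on $X_f$, we have $R\iota=\beta\pi$ for an equivariant homomorphism $\beta:Y\to\T^V$. Let $v$ be the lift of $\beta$ with values in $[0,1)^V$. Take $u$ from theorem \ref{thm:rounding} and let $\sigma:Y\to\T^V$ be its reduction mod $\Z$. Then $\sigma$ is equivariant and $R\sigma=\beta$ on an invariant conull set $Y_0$. For $x\in\pi^{-1}(Y_0)$ define
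$$r(x):=\iota(x)-\sigma(\pi(x)).$$
Then $Rr(x)=0$, so $r(x)\in X_f$. Also $r$ is equivariant and $r(x+k)=r(x)+k$ for $k\in X_f$. Thus $r$ maps each coset of $X_f$ over $Y_0$ bijectively onto $X_f$, and it takes the translation-invariant probability measure on the coset to Haar measure. It follows that $(r,\pi):X\to X_f\times Y$ is a measure-conjugacy.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Since $R^*$ is injective on $(\Z\Gamma)^n\subset l^2(V)$, the dual map $R:\T^V\to\T^V$ is onto. So it identifies $\T^V/X_f$ with $\T^V$. This is a Bernoulli shift with non-atomic base, so it is essentially free and isomorphic to $[0,1]^\Gamma$. Theorem \ref{thm:split} with $X=\T^V$ gives the first statement.

In particular $\Gamma\cc X_f$ is mixing. By [TD15], in a nontrivial mixing action there is a finite normal subgroup $N$ that equals the stabilizer of almost every point. Haar measure has full support, so $N$ acts trivially on $X_f$. Therefore the action is essentially free if it is faithful. It is also essentially free if $X_f\ne0$ and $\Gamma$ has no nontrivial finite normal subgroup.

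Now let $\Gamma$ be amenable. Essentially free factors of Bernoulli shifts are Bernoulli, and Bernoulli shifts are classified by entropy [OW87]. The entropy of $X_f$ is $\log\det(f)$ by [LT14].
\end{proof}

Combining the two theorems gives actual isomorphisms for underdetermined systems over any group.

\begin{cor}
Let $f$ satisfy \eqref{eq:S} and let $h$ be any $n\times m$ matrix over $\Z\Gamma$, with $m\ge1$. Then the action on
$$X=\{(x,x')\in(\T^n)^\Gamma\times(\T^m)^\Gamma:\ x\cdot f^*+x'\cdot h^*=0\}$$
is Bernoulli.
\end{cor}

\begin{proof}
Since $R$ is onto, the map $(x,x')\mapsto x'$ is onto, and its kernel is $X_f$. So $X\cong X_f\times(\T^m)^\Gamma\cong[0,1]^\Gamma$.
\end{proof}

\begin{cor}\label{cor:sofic}
Let $\Gamma$ be sofic and let $f$ satisfy \eqref{eq:S}.
\begin{enumerate}
\item $X_f$ has completely positive entropy for every sofic approximation.
\item $\det(f)>1$ unless $f$ is invertible in $M_n(\Z\Gamma)$.
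\item If the action is faithful, it is weakly isomorphic to a Bernoulli shift: each is a factor of the other.
\end{enumerate}
\end{cor}

\begin{proof}
Every nontrivial factor of a Bernoulli shift has positive sofic entropy [Ke14]. This gives the first item. The entropy of $X_f$ is $\log\det(f)$ by [Ha16], so $\det(f)>1$ unless $X_f=0$. In that case $f$ has a left inverse $h$ over $\Z\Gamma$. Then $(fh-1)f=0$, and injectivity gives $fh=1$.

For the third item we may assume that $\Gamma$ is non-amenable. A free ergodic action of positive sofic entropy factors onto a nontrivial Bernoulli shift [Se20]. Over a non-amenable group, every such shift factors onto $[0,1]^\Gamma$ [Bo19].
\end{proof}

For earlier results in the direction of the first two items, under summability or square-summability assumptions, see [CL15] and [Ha21b].

Let $\Lambda$ be a Polish group with a bi-invariant metric, for example a countable or compact metrizable group. An action is {\em $\Lambda$-cocycle superrigid} if every measurable cocycle into $\Lambda$ is cohomologous to a homomorphism $\Gamma\to\Lambda$. Popa proved that $[0,1]^\Gamma$ has this property for all countable or compact metrizable $\Lambda$ in two cases: when $\Gamma$ has property (T) [Po07], and when $\Gamma$ has an infinite normal subgroup with non-amenable centralizer [Po08]. The property need not pass to factors. It does pass to $X_f$.

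\begin{cor}
If $f$ satisfies \eqref{eq:S} and $[0,1]^\Gamma$ is $\Lambda$-cocycle superrigid, then so is $X_f$.
\end{cor}

\begin{proof}
This is the usual weak mixing argument of [Po07]. Let $B=[0,1]^\Gamma$ and let $c$ be a cocycle on $X_f$. By theorem \ref{thm:main},
$$c(\gamma,x)=b(\gamma x,\gamma y)\chi(\gamma)b(x,y)^{-1}$$
for some measurable $b:X_f\times B\to\Lambda$ and some homomorphism $\chi$. The map $(x,y,y')\mapsto b(x,y)^{-1}b(x,y')$ is equivariant for conjugation by $\chi$, which is an isometric action on $\Lambda$. Since $X_f\times B\times B$ is weakly mixing, this map is almost surely a constant $\kappa$. Comparing three independent points $y,y',y''$ gives $\kappa^2=\kappa$. So $\kappa=1$, and $b$ depends only on $x$.
\end{proof}

\section{Weak containment}\label{sec:weak}

Here we assume only that $F(0)=0$. As in [Bo11] and [Ha19], we apply an approximate inverse of $R$ to independent integers. We choose the law of these integers so that its Fourier transform has small support.

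\begin{proof}[Proof of theorem \ref{thm:weak}]
Let $L\ge1$ bound the $l^1$-norms of the rows of $R^*$, and let $\theta=1/(2L)$. Choose a smooth even real function $\psi$ on $\T$, supported in $(-\theta/2,\theta/2)$, with $\int\psi^2=1$. Then $\kappa(k):=|\widehat\psi(k)|^2$ is a symmetric probability measure on $\Z$ with finite variance. Its Fourier transform $\widehat\kappa=\psi*\psi$ vanishes at every $t$ with $\dist(t,\Z)\ge\theta$.

Let $z\in\Z^V$ have law $\kappa^V$. The series that define $A_sz$ converge in $L^2$. Let $\mu_s$ be the law of $A_sz$ mod $\Z$. Then $(\T^V,\mu_s)$ is a factor of $[0,1]^\Gamma$. For $m\in(\Z\Gamma)^n$,
$$\widehat{\mu_s}(m)=\int\exp\big(2\pi i\langle z,A_s^*m\rangle\big)\,d\kappa^V(z)=\prod_{j\in V}\widehat\kappa\big((A_s^*m)(j)\big).$$
We compute the limit as $s\to0$.

If $m=R^*k$ with $k\in(\Z\Gamma)^n$, then $A_s^*m=q_sk\to k$ in $l^2(V)$. So $\langle z,A_s^*m\rangle$ converges in $L^2$ to the integer $\langle z,k\rangle$, and $\widehat{\mu_s}(m)\to1$.

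Now suppose $m\notin R^*(\Z\Gamma)^n$. The operator $R^*A_s^*$ is the spectral projection of $|R|$ for $[\lambda(s),\infty)$, and it tends strongly to $1$. So for small $s$ we have $\|m-R^*A_s^*m\|_\infty<1/2$. If $\widehat{\mu_s}(m)\ne0$ for such an $s$, then $\|A_s^*m-k\|_\infty\le\theta$ for some $k\in\Z^V$. This $k$ has finite support because $A_s^*m\in l^2(V)$. Then $\|m-R^*k\|_\infty<1/2+L\theta=1$. Both vectors are integral, so $m=R^*k$, a contradiction. Hence $\widehat{\mu_s}(m)=0$ for small $s$.

We have shown that $\mu_s$ converges weak* to Haar measure on $X_f$. The invariant measures weakly contained in a given action form a weak* closed set [Bo11, proposition 5.2]. This proves the first statement. Bernoulli shifts over non-amenable groups are strongly ergodic, and strong ergodicity passes to weakly contained actions. This proves the second.
\end{proof}

\section{A principal action that is not Bernoulli}\label{sec:example}

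Popa used first cohomology to show that $\T^\Gamma/\T$ is not Bernoulli when $\Gamma$ has property (T) [Po06]. We show that the same obstruction occurs for an action of finite entropy defined by a single element of $\Z\Gamma$.

Let $\Gamma=\langle a,b\mid a^2=b^3\rangle$. This group is torsion-free, residually finite and non-amenable, and $a^2$ generates an infinite central subgroup. Put
$$p=1+b+b^2,\qquad f=1+a+p,\qquad g=2-a-b.$$
The coefficients of $g$ sum to zero. So $X_g$ contains the group of constant configurations, which we denote by $\T$.

\begin{lem}\label{lem:quotient}
The algebraic actions $X_f$ and $X_g/\T$ are isomorphic.
\end{lem}

\begin{proof}
The dual of $X_g/\T$ is $I/\Z\Gamma g$, where $I$ is the augmentation ideal. As a left module, $I$ is presented by the generators $e_a=a-1$ and $e_b=b-1$ and by the Fox derivatives of the relator $a^2b^{-3}$. That is, its only relation is
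$$(1+a)e_a-pe_b=0.$$
Passing to the quotient by $g=-(e_a+e_b)$ imposes $e_b=-e_a$. This leaves one generator $e_a$ and one relation $(1+a+p)e_a=0$. So $I/\Z\Gamma g\cong\Z\Gamma/\Z\Gamma f$.
\end{proof}

\begin{lem}\label{lem:spectrum}
The element $g$ is invertible on $l^2(\Gamma)$. Moreover $F_f(\lambda)=O(\lambda)$ and $\det(f)=2$.
\end{lem}

\begin{proof}
By Kesten's criterion, there is a $c>0$ such that $(g+g^*)/2\ge c$ on $l^2(\Gamma)$. So $g$ is invertible and $\|\xi\cdot g\|\ge c\|\xi\|$ for all $\xi$. From $(1+a)(a-1)=p(b-1)$ we get
\begin{equation}\label{eq:fg}
f(a-1)=-pg.
\end{equation}
Hence $\|\xi\cdot p\|\le(2/c)\|\xi\cdot f\|$ for all $\xi$, and so $F_f(\lambda)\le F_p(2\lambda/c)$. This is $O(\lambda)$, because $b$ has infinite order and $1+t+t^2$ has simple zeros.

There is a homomorphism $\Gamma\to\Z$ with $a\mapsto3$ and $b\mapsto2$. So $\Tr((a+b)^k)=0$ for $k\ge1$. The power series for the logarithm then gives $\det(2-r(a+b))=2$ for $0\le r<1$. The determinant is continuous on invertible operators, so $\det(g)=2$. Finally $\det(a-1)=\det(p)=1$, since these are Mahler measures of cyclotomic polynomials. Multiplicativity and (\ref{eq:fg}) give $\det(f)=2$.
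\end{proof}

\begin{proof}[Proof of theorem \ref{thm:example}]
By lemma \ref{lem:spectrum} and theorem \ref{thm:main}, $X_g$ is a factor of a Bernoulli shift. By lemma \ref{lem:quotient}, so is $X_f$. Hence $X_f$ has completely positive entropy [Ke14]. Its entropy is $\log\det(f)=\log2$ by [Ha16]. It is a nontrivial mixing action of a torsion-free group, so it is essentially free [TD15].

Suppose that $X_f\times Y$ is Bernoulli. After multiplying $Y$ by $[0,1]^\Gamma$, we may assume $X_f\times Y\cong[0,1]^\Gamma$. The group $\T$ of constants acts freely on $X_g\times Y$ by translation in the first coordinate. This action commutes with $\Gamma$, and its quotient is $X_f\times Y$. A Borel section identifies $X_g\times Y$ with a skew product
$$\gamma(z,t)=(\gamma z,\ t+c(\gamma,z)),\qquad z\in X_f\times Y,\ t\in\T,$$
for a measurable cocycle $c$.

Since $\Gamma$ is non-amenable with infinite center, Popa's theorem [Po08] applies. It gives a measurable $\beta:X_f\times Y\to\T$ and a homomorphism $\chi:\Gamma\to\T$ with
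$$c(\gamma,z)=\beta(\gamma z)+\chi(\gamma)-\beta(z).$$
Then $(z,t)\mapsto\exp\big(2\pi i(t-\beta(z))\big)$ is a non-constant eigenfunction on $X_g\times Y$. But $X_g$ and $Y$ are both factors of Bernoulli shifts, so their product is mixing. This is a contradiction.
\end{proof}

\end{document}
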